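\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fz}{\mathfrak z}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\inte}{\operatorname{int}}

\title[Convex bodies with mirror symmetric sections]
{Rigidity of convex bodies with mirror symmetric sections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
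We determine the convex bodies in $\R^{n+1}$, $n\geq2$, all of whose
hyperplane sections are mirror symmetric. They are the ellipsoids and
the bodies invariant under the rotations about an affine subspace of
codimension two. No smoothness is assumed. For $n=2$ this proves a
conjecture of K.~Bezdek. We also solve the corresponding problem for
sections of every intermediate dimension.
\end{abstract}

\maketitle

\section{Introduction}

Symmetry of the sections of a convex body can determine the body
itself. A theorem going back to Brunn says that a convex body in
$\R^3$ with centrally symmetric planar sections is an ellipsoid.
Aitchison, Petty and Rogers \cite{APR} and Larman \cite{Larman} showed
that the sections through a single point suffice, provided that this
point is not a center of the body. Mirror symmetry is less
restrictive, since every planar section of a body of revolution has an
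axis of symmetry.

Throughout, a \emph{section} of a convex body is its intersection with
an affine subspace that meets its interior. We say that a convex body
has \emph{type $j$} if there is an affine subspace of codimension $j$
in its affine hull such that every isometry fixing this subspace
pointwise preserves the body. Type $1$ means mirror symmetry. A body
of type $n$ in $\R^{n+1}$ is a body of revolution about a line.

K.~Bezdek conjectured that a convex body in $\R^3$ whose planar
sections all have an axis of symmetry is an ellipsoid or a body of
revolution; see \cite{Odor,Montejano,AZ}. Montejano \cite{Montejano}
proved by a topological argument that, if the sections through a fixed
interior point have this property, then one of them is a disk.
Jer\'onimo-Castro, Montejano and Morales-Amaya \cite{JMM}
characterized the ball by the existence of a false axis of revolution.
Alfonseca and Zawalski \cite{AZ} proved versions of the conjecture in
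all dimensions under an alignment condition on the reflections.

Sections with rotational symmetry also arise in the work of Bor,
Hern\'andez-Lamoneda, Jim\'enez-Desantiago and Montejano \cite{BHJM}
on Banach's isometric conjecture. Zawalski \cite{Zawalski} treated
sufficiently smooth origin-symmetric bodies whose central sections are
affine bodies of revolution. These results do not decide Bezdek's
conjecture, in which the mirror may depend on the section in an
arbitrary way.

The expected examples are easy to describe. Every section of an
ellipsoid is mirror symmetric. If a body has type $j+1$, then the
reflections in those of its mirrors that are perpendicular to a given
hyperplane show that the corresponding section has type $j$. We prove
that there are no other examples.

\begin{theorem}\label{thm:main}
Let $K\subset\R^{n+1}$ be a convex body, where $n\geq2$, and let
$1\leq j\leq n$. Suppose that each hyperplane section of $K$ is an
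ellipsoid or has type $j$. Then $K$ is an ellipsoid or has type $j+1$.
\end{theorem}

The case $n=2$, $j=1$ is Bezdek's conjecture. Iterating the theorem
settles the problem for sections of any dimension.

\begin{corollary}\label{cor:main}
Let $K\subset\R^{n+1}$ be a convex body and let $2\leq k\leq n$. All
$k$-dimensional sections of $K$ are mirror symmetric if and only if
$K$ is an ellipsoid or has type $n+2-k$. In particular, all planar
sections have an axis of symmetry if and only if $K$ is an ellipsoid
or a body of revolution.
\end{corollary}

The difficulty is that a reflection of a section need not respect the
way in which $\partial K$ crosses the hyperplane. Our approach
resembles the boundary rigidity argument of Gao, Luo, Ma and Yin
\cite[Sections~3 and~4]{GLMY} for Lagrangian balls with capillary
boundary. There, contact angle conditions impose more equations along
the boundary than there are unknowns. Every solution that is not
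adapted to the interior symmetry is then excluded, by differentiating
a boundary ODE for surfaces and by a compatibility condition in higher
dimensions.

We consider the caps that hyperplanes cut from
$\partial K$. Varying the hyperplane gives $n$ equations for one
unknown function, which compares the contact angles at two mirror
points. Unless the section is an ellipsoid, this function must vanish
for almost every hyperplane. The interior part of \cite{GLMY}, which
concerns Codazzi tensors, has no counterpart; here parallel sections carry
the symmetry away from the boundary of the cap. The related idea of
differentiating a family of equivalences between sections, in order to
obtain polynomial vector fields tangent to them, appears in the work
of Ivanov \cite{Ivanov} and of Ivanov, Mamaev and Nordskova
\cite{IMN}.

Section~2 contains the auxiliary results and the contact angle
identity. We solve the boundary system for $n=2$ in Section~3 and for
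$n\geq3$ in Section~4. In Section~5 we pass from local to global
symmetry.

\section{Preliminaries}

We use standard facts on convex bodies from \cite{Schneider}. A
boundary point is \emph{regular} if it has a unique supporting
hyperplane. Almost every boundary point is regular, and the outer unit
normal $\nu$ is continuous on the set of regular points. Open subsets
of $\partial K$ are understood to be relatively open and nonempty.

\subsection{Reflections and Killing fields}

Let $V$ be the space of affine functions on $\R^{n+1}$, with the
semidefinite product $\langle a,b\rangle=\langle\nabla a,\nabla
b\rangle$. The manifold
\[
 \cH=\{\pi\in V:\langle\pi,\pi\rangle=1\}
\]
parametrizes oriented hyperplanes, and $T_\pi\cH=\pi^\perp$. For
$m\in\cH$ and $a,b\in V$, put
\[
 r_m(p)=p-2m(p)\nabla m,\qquad Z_{a,b}=a\nabla b-b\nabla a .
\]
Thus $r_m$ is the reflection in $\{m=0\}$. The field $Z_{a,b}$ is a
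Killing field, and it is nonzero when $a$ and $b$ are linearly
independent. For a subspace $E\subset V$, let $\fz(E)$ be the span of
the fields $Z_{a,b}$ with $a,b\in E$.

We say that $p(s)$ has \emph{velocity} $v$ if $(p(s)-p(0))/s\to v$,
possibly only along a specified sequence $s\to0$. Suppose that
$m(s)\in\cH$ and $p(s)\in\R^{n+1}$ start at $m$ and $p$ with
velocities $b$ and $v$. Since $b\perp m$, differentiation shows that
\begin{equation}\label{eq:velocity}
 r_m r_{m(s)}p(s)\quad\text{has velocity}\quad v+2Z_{b,m}(p).
\end{equation}

A Killing field $Z$ is \emph{tangent} to an open set
$U\subset\partial K$ if $\langle Z,\nu\rangle=0$ at all regular points
of $U$. By continuity, it suffices to check this on a dense set of
regular points.

\begin{lemma}\label{lem:flow}
Let $Z$ be tangent to $U$, and let $\varphi_t$ be its flow. Each point
of $U$ has a neighborhood in which $\varphi_t(K)$ coincides with $K$
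for all small $t$. If $U=\partial K$, then $\varphi_t(K)=K$ for all
$t$.
\end{lemma}

\begin{proof}
Let $\phi$ be a smooth function supported in a small ball about a
point of $U$. Since $Z$ is divergence-free, for small $t$ we have
\[
 \frac{d}{dt}\int_K\phi\circ\varphi_t
 =\int_{\partial K}(\phi\circ\varphi_t)\langle Z,\nu\rangle=0 .
\]
Hence $\varphi_t(K)$ and $K$ agree almost everywhere in that ball.
Both sets are the closures of their interiors, so they agree
everywhere in it. If $U=\partial K$, the computation holds for all
$\phi$ and all $t$.
\end{proof}

For a linear space $\fh$ of Killing fields, write
$\fh(p)=\{Z(p):Z\in\fh\}$ and $\rk\fh=\max_p\dim\fh(p)$, where $p$
ranges over $\R^{n+1}$.

\begin{lemma}\label{lem:rank}
Suppose that $\fh$ is tangent to $U$. Then $\rk\fh\leq n$. Moreover,
every linear space $\fh'\supset\fh$ of Killing fields with
$\rk\fh'=\rk\fh$ is tangent to $U$.
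\end{lemma}

\begin{proof}
Killing fields are polynomial, so $\dim\fh(q)=\rk\fh$ on a dense
subset of $\R^{n+1}$. Choose such a point $q\in\inte K$ close to a
given point of $U$, and let $p\in U$ be a nearest boundary point. A
ball contained in $K$ touches $\partial K$ at $p$. Thus $p$ is regular
and $q$ lies on the normal line at $p$.

If $Z\in\fh$ vanishes at $p$, its flow fixes $p$. By
Lemma~\ref{lem:flow} it also fixes $\nu(p)$, and therefore $Z(q)=0$.
It follows that $\dim\fh(p)\geq\dim\fh(q)$. So $\dim\fh(p)=\rk\fh$ on
a dense set of regular points of $U$. At these points
$\fh'(p)=\fh(p)\subset\nu(p)^\perp$, which gives both assertions.
\end{proof}

\subsection{Quadrics}

Let $\cH_K\subset\cH$ be the open set of those $\pi$ that vanish
somewhere in $\inte K$. For $\pi\in\cH_K$, set
\[
 C_\pi=K\cap\{\pi=0\},\qquad \partial C_\pi=\partial K\cap\{\pi=0\}.
\]
The next lemma is classical in nature; compare \cite{Burton}. We
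include a proof of the form we need.

\begin{lemma}\label{lem:quadric}
\leavevmode
\begin{enumerate}
\item A convex body whose boundary lies in the zero set of a nonzero
polynomial $Q$ of degree at most two is an ellipsoid.
\item Suppose that $C_\pi$ is an ellipsoid for all $\pi$ in a nonempty
open set $\cO\subset\cH_K$. Then, for some $\pi\in\cO$, a neighborhood
of $\partial C_\pi$ in $\partial K$ lies in the zero set of an
irreducible quadratic polynomial.
\end{enumerate}
\end{lemma}

\begin{proof}
We repeatedly use the following observation. A polynomial of degree at
most two that vanishes on the boundary of a convex body and at an
interior point $o$ is zero, because it has three zeros on each line
through $o$.

In (1) we may therefore assume that $Q(o)<0$ at an interior point $o$.
On each line through $o$, the polynomial has zeros on both sides of
$o$. Hence its quadratic part is positive definite, and the body is
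$\{Q\leq0\}$.

For (2), choose $\pi_0,\pi_1,\pi_2\in\cO$ with independent gradients
and a common zero $o\in\inte K$. Normalize the equations $q_0,q_1$ of
$\partial C_{\pi_0},\partial C_{\pi_1}$ by $q_i(o)=-1$. They agree on
$\{\pi_0=\pi_1=0\}$, so they are restrictions of one quadratic
polynomial $Q$. Take $p\in\partial C_{\pi_2}$ with
$\pi_0(p)\pi_1(p)\neq0$. After adding a multiple of $\pi_0\pi_1$, we
have $Q(p)=0$.

Let $\pi$ be close to $\pi_2$ with $\pi(p)=0$. Then $\pi,\pi_0,\pi_1$
have a common zero $o'\in\inte K$, and $Q(o')<0$. Normalize the
equation $q$ of $\partial C_\pi$ by $q(o')=Q(o')$. By the observation,
$Q-q$ vanishes on $\{\pi=\pi_0=0\}$ and on $\{\pi=\pi_1=0\}$. On
$\{\pi=0\}$ it is therefore a constant multiple of $\pi_0\pi_1$.
Evaluation at $p$ shows that the constant is zero.

In particular, $Q$ restricts to an equation of $\partial C_{\pi_2}$,
so $Q$ is irreducible. The argument can now be repeated with a second
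point $\tilde p\in\partial C_{\pi_2}$ in place of $p$. The hyperplanes
close to $\{\pi_2=0\}$ that pass through $p$ or $\tilde p$ cover a
neighborhood of $\partial C_{\pi_2}$.
\end{proof}

\subsection{Lipschitz families of mirrors}

Let $G_\pi$ be the group of isometries of $\R^{n+1}$ that preserve the
function $\pi$ and the set $C_\pi$. It is the symmetry group of the
section. A \emph{mirror} of $C_\pi$ is an element $m\in\cH$ with
$r_m\in G_\pi$. In particular, $m\perp\pi$.

\begin{lemma}\label{lem:selection}
Every nonempty open subset of $\cH_K$ contains an open set $\cO$, with
a point $\pi_0\in\cO$ and a Lipschitz map $g:\cO\to\Isom(\R^{n+1})$,
such that
\[
 g_{\pi_0}=\operatorname{id},\qquad \pi\circ g_\pi=\pi_0,\qquad
 G_\pi=g_\pi G_{\pi_0}g_\pi^{-1}\quad\text{for all }\pi\in\cO .
\]
\end{lemma}

\begin{proof}
On a small open set, choose isometries $h_\pi$ that depend smoothly on
$\pi$ and satisfy $\pi\circ h_\pi=x_{n+1}$. The radial functions of
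the bodies $h_\pi^{-1}(C_\pi)\subset\R^n$ about a common interior
point are uniformly Lipschitz in $\pi$. Hence the integral of any
polynomial over these bodies is Lipschitz in $\pi$. We compose $h_\pi$
with a translation of $\R^n$ so that all centroids are at the origin.
The family $h_\pi$ remains Lipschitz.

Let $M_d(\pi)$ be integration over $h_\pi^{-1}(C_\pi)$, regarded as a
linear functional on the polynomials of degree at most $d$. Let
$S_d(\pi)$ be its stabilizer in $O(n)$. These compact groups decrease
with $d$. By the Weierstrass theorem, their intersection is the
symmetry group of $h_\pi^{-1}(C_\pi)$. Choose $\pi_0$ and $d$ so that
$S_d(\pi_0)$ has the least possible dimension and, subject to this,
the least number of components.

Fix an $O(n)$-invariant inner product on the functionals. For $M$
close to $M_d(\pi_0)$, the orbit of $M_d(\pi_0)$ has a unique point
nearest to $M$. It can be written as $k(M)M_d(\pi_0)$, where
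$k(M)\in O(n)$ is smooth in $M$ and $k(M_d(\pi_0))=I$. The stabilizer
of $M$ fixes this nearest point. Thus, for $\pi$ close to $\pi_0$ and
$k_\pi=k(M_d(\pi))$,
\[
 S_{d'}(\pi)\subset S_d(\pi)\subset k_\pi S_d(\pi_0)k_\pi^{-1}
 \qquad\text{for all }d'\geq d .
\]
By minimality, all these inclusions are equalities. We may take
$g_\pi=h_\pi k_\pi h_{\pi_0}^{-1}$.
\end{proof}

\subsection{The contact angle identity}\label{sub:identity}

From here to the end of Section~4, we fix $\cO,\pi_0,g$ as in
Lemma~\ref{lem:selection}. We assume that no $C_\pi$ with $\pi\in\cO$
is an ellipsoid, and that $C_{\pi_0}$ has a mirror $m_0$. Put
\[
 \Sigma=\{m_0\circ h:h\in G_{\pi_0}\},\qquad
 \Sigma_\pi=\{\sigma\circ g_\pi^{-1}:\sigma\in\Sigma\}.
\]
Then $\Sigma_\pi$ is a $G_\pi$-orbit of mirrors of $C_\pi$. It is a
compact submanifold of $\cH$.

Call $\pi\in\cO$ \emph{good} if $g$ is differentiable at $\pi$ and
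almost every point of $\partial C_\pi$, for the $(n-1)$-dimensional
measure, is regular on $\partial K$. By Rademacher's theorem and the
coarea inequality, almost every $\pi$ is good.

Fix a good $\pi$ and a mirror $m=\sigma\circ g_\pi^{-1}\in\Sigma_\pi$.
Consider the $n$-dimensional space
\[
 W=\{a\in V:a\perp\pi,\ a\perp m\}.
\]
For $a\in W$, let $La$ be the derivative of
$\tilde\pi\mapsto\sigma\circ g_{\tilde\pi}^{-1}$ at $\pi$ in the
direction $a$. Differentiating $\langle m,m\rangle=1$ and
$\langle m,\pi\rangle=0$ gives $La\in W$. Thus $L$ is an endomorphism
of $W$.

Let $p\in\partial C_\pi$ be regular on $\partial K$. Then $C_\pi$ has
a unique outer unit normal $\eta$ at $p$ within its hyperplane, and
$\nu(p)$ is a positive multiple of
\[
 \eta+\alpha(p)\nabla\pi .
\]
The function $\alpha$ is the cotangent of the contact angle between
$\partial K$ and the hyperplane. Write $\alpha^*(p)=\alpha(r_mp)$.
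Both functions are defined almost everywhere on $\partial C_\pi$.

\begin{lemma}\label{lem:identity}
If $p\in\partial C_\pi$ and $r_mp$ are regular points of $\partial K$,
then
\begin{equation}\label{eq:identity}
 (\alpha^*-\alpha)(p)\,a(p)=2\langle Z_{La,m}(p),\eta\rangle
 \qquad\text{for all }a\in W .
\end{equation}
\end{lemma}

\begin{proof}
Take a curve $\pi(s)$ through $\pi$ with velocity $a$, and put
$m(s)=\sigma\circ g_{\pi(s)}^{-1}$. Choose
$p(s)\in\partial C_{\pi(s)}$ with $|p(s)-p|=O(|s|)$. Along a sequence
$s\to0$, these points have a velocity $v$. Since $p(s)$ lies on
$\{\pi(s)=0\}$ and on $\partial K$,
\[
 \langle v,\nabla\pi\rangle=-a(p),\qquad
 \langle v,\eta\rangle=\alpha(p)a(p).
\]
The points $r_{m(s)}p(s)$ also lie on $\partial K$. Hence
$r_mr_{m(s)}p(s)$ lies on $r_m(\partial K)$, whose normal at $p$ is a
multiple of $\eta+\alpha^*(p)\nabla\pi$. By \eqref{eq:velocity},
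\[
 \langle v+2Z_{La,m}(p),\ \eta+\alpha^*(p)\nabla\pi\rangle=0 .
\]
Since $Z_{La,m}\perp\nabla\pi$, this is \eqref{eq:identity}.
\end{proof}

Choose Euclidean coordinates $(x,y,z)$ with $x=m$, $z=\pi$ and
$y\in\R^{n-1}$. Then $W$ consists of the affine functions of $y$, and
\[
 C_\pi=\{(x,y,0):y\in D,\ |x|\leq f(y)\},
\]
where $D$ is a convex body and $f$ is concave and positive on
$\inte D$. Define
\begin{equation}\label{eq:definitions}
 \Psi=\tfrac12\bigl(f^2+|y|^2\bigr),\qquad
 w=\sqrt{1+|\nabla f|^2},\qquad
 \delta(y)=\tfrac12w\,(\alpha^*-\alpha)(f(y),y,0).
\end{equation}
On the graph $x=f(y)$ we have $\eta=(1,-\nabla f)/w$. Also
$Z_{b,m}=b\,\partial_x-x\nabla b$ for $b\in W$. Therefore
\eqref{eq:identity} becomes
\begin{equation}\label{eq:system}
 \delta\,a=La+f\langle\nabla(La),\nabla f\rangle
 \qquad\text{a.e. in }D,\quad\text{for all }a\in W .
\end{equation}
These are $n$ equations for the single function $\delta$.

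\begin{lemma}\label{lem:alternative}
One of the following holds.
\begin{enumerate}
\item[(i)] We have $\alpha^*=\alpha$ almost everywhere on
$\partial C_\pi$, and $La\in T_m\Sigma_\pi$ for all $a\in W$.
\item[(ii)] The map $L$ is invertible, $a_0=L^{-1}1$ is not constant,
and the functions $a_i=L^{-1}y_i$ satisfy
\begin{equation}\label{eq:exceptional}
 a_0\,\delta=1,\qquad a_0\,\partial_i\Psi=a_i
 \qquad\text{a.e. in }D,\quad 1\leq i\leq n-1 .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
First let $p\in\partial C_\pi$ lie over $\partial D$, with $p$ and
$r_mp$ regular. Then $\eta\perp\partial_x$, so the supporting
hyperplane of $K$ at $p$ contains $r_mp$. The two points therefore
have the same normal, and $\alpha^*(p)=\alpha(p)$. By
\eqref{eq:identity},
\begin{equation}\label{eq:vertical}
 x(p)\langle\nabla(La),\eta\rangle=0\qquad\text{for all }a\in W .
\end{equation}

Suppose that $La=0$ for some $a\neq0$. Equation \eqref{eq:system}
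gives $\delta=0$ almost everywhere. Together with the preceding
paragraph, this shows that $\alpha^*=\alpha$ almost everywhere on
$\partial C_\pi$. By \eqref{eq:identity}, each field $Z_{La,m}$ with
$a\in W$ is tangent to $\partial C_\pi$. By Lemma~\ref{lem:flow},
applied within the hyperplane, its flow lies in $G_\pi$. The
derivative of the function $m$ along this field is $La$. Hence
$La\in T_m\Sigma_\pi$, and (i) holds.

Suppose now that $L$ is invertible. Substituting $a_0$ and $a_i$ into
\eqref{eq:system} gives $\delta a_0=1$ and
$\delta a_i=\partial_i\Psi$, which is \eqref{eq:exceptional}.

If $a_0$ were constant, the locally Lipschitz function $\Psi$ would
have an affine gradient. Then $f^2$ would agree on $\inte D$ with a
polynomial $P$ of degree at most two. If $P$ were positive at a point
of $\partial D$, the part of $\partial C_\pi$ over $\partial D$ with
$x\neq0$ would have positive measure. This contradicts
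\eqref{eq:vertical}, because $L$ is onto. So $P=0$ on $\partial D$,
and $\partial C_\pi\subset\{x^2=P(y)\}$. Lemma~\ref{lem:quadric}(1)
would then make $C_\pi$ an ellipsoid, contrary to our assumption. Thus
(ii) holds.
\end{proof}

\section{Contact angle rigidity for surfaces}

In this section $n=2$. We show that alternative (ii) can occur only
for a null set of planes. The section $C_{\pi_0}$ is not a disk, so
$G_{\pi_0}$ and $\Sigma$ are finite. It is therefore enough to treat
one $\sigma\in\Sigma$.

\subsection{The boundary ODE}

Choose $y_0\in\cH$ orthogonal to $\sigma$ and $\pi_0$. We use the
moving coordinates
\[
 x=\sigma\circ g_\pi^{-1},\qquad y=y_0\circ g_\pi^{-1},\qquad z=\pi .
\]
They define an interval $D_\pi$ and functions $f_\pi,\Psi_\pi$ for
every $\pi\in\cO$. The assertion to be proved is local in $\pi$. We
may thus assume that a fixed compact interval $J$ lies in the interior
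of every $D_\pi$, and that $\pi\mapsto f_\pi$ is Lipschitz with values
in $C(J)$.

Suppose that (ii) holds at $\pi$. Write $a_0=\kappa(y-\tau)$ with
$\kappa\neq0$. Since $a_0$ and $a_1$ are independent,
\eqref{eq:exceptional} reads $\Psi'=A+c/(y-\tau)$ with $c\neq0$. The
function $\Psi$ is bounded, so $\tau\notin D_\pi$. Integration gives
\begin{equation}\label{eq:log}
 \Psi=Ay+A_0+c\log|y-\tau|,\qquad
 \delta=\frac{1}{\kappa(y-\tau)} .
\end{equation}
Such functions do describe convex curves. To exclude them, we
differentiate in the one direction that has not yet been used.

\subsection{Tilting the plane}

\begin{lemma}\label{lem:tilt}
Let $\pi$ be good, and let a dot denote the derivative at $s=0$ along
$\pi(s)=\cos s\,\pi+\sin s\,m$. There is a constant $\mu$ such that
\begin{equation}\label{eq:tilt}
 \dot\Psi=-\mu ff'-\delta f^2\qquad\text{a.e. in }J .
\end{equation}
\end{lemma}

\begin{proof}
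The coordinate functions remain orthonormal, and $\dot z=x$. Hence
\[
 \dot x=b(y)-z,\qquad \dot y=\mu-b'x
\]
for an affine function $b$ with slope $b'$ and a constant $\mu$. Fix
$t\in J$ such that the two points $(\pm f(t),t,0)$ are regular. Let
$u$ be any limit of the bounded difference quotients
$(f_{\pi(s)}(t)-f(t))/s$. Along the corresponding sequence, the points
of $\partial K$ with moving coordinates $(\pm f_{\pi(s)}(t),t,0)$ have
velocities
\[
 (u-b,\ b'f-\mu,\ -f),\qquad(-u-b,\ -b'f-\mu,\ f).
\]
The normals of $\partial K$ at these points are multiples of
$(1,-f',\alpha w)$ and $(-1,-f',\alpha^*w)$. Here $\alpha$ and
$\alpha^*$ are evaluated at the first point. Therefore
\begin{align*}
 u-b-f'(b'f-\mu)-\alpha wf&=0,\\
 u+b+f'(b'f+\mu)+\alpha^*wf&=0 .
\end{align*}
Adding these equations gives $u=-\mu f'-\delta f$. The limit does not
depend on the sequence, so $\dot f(t)$ exists and equals $u$. Finally,
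$\dot\Psi=f\dot f$.
\end{proof}

\subsection{Symmetry of the contact angle}

\begin{proposition}\label{prop:surface}
If $n=2$, then for almost every $\pi\in\cO$, alternative \textup{(i)}
of Lemma~\ref{lem:alternative} holds for every $m\in\Sigma_\pi$.
\end{proposition}

\begin{proof}
Fix $t_0\in J$ and define a bounded operator on $L^2(J)$ by
\[
 (Tu)(t)=tu(t)-\int_{t_0}^tu .
\]
For smooth $u$ we have $(Tu)'=tu'$. Let $P$ be the orthogonal
projection onto the orthogonal complement of the polynomials of degree
at most two, and set
\[
 F(\pi)=P\Psi_\pi\wedge PT\Psi_\pi\in\Lambda^2L^2(J).
\]
The maps $\pi\mapsto\Psi_\pi$ and $F$ are locally Lipschitz with
values in Hilbert spaces. They are therefore differentiable almost
everywhere, and $dF=0$ at almost every zero of $F$. It suffices to
exclude (ii) at a good $\pi$ where both maps are differentiable and
where $F(\pi)=0$ implies $dF(\pi)=0$.

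Suppose that (ii) holds at such a point. By \eqref{eq:log}, the
function $(y-\tau)\Psi'$ is affine. Hence $PT\Psi=\tau P\Psi$, and so
$F(\pi)=0$. Moreover, $P\Psi\neq0$ because $c\neq0$. Differentiating
$F$ along the curve of Lemma~\ref{lem:tilt}, we get
\[
 0=\dot F=P\Psi\wedge P(T-\tau)\dot\Psi .
\]
Consequently,
\begin{equation}\label{eq:linearized}
 (T-\tau)\dot\Psi=\lambda\Psi+\text{a polynomial}
\end{equation}
for some $\lambda\in\R$.

On the other hand, $ff'=\Psi'-y$ and $f^2=2\Psi-y^2$. Equations
\eqref{eq:log} and \eqref{eq:tilt} thus give
\[
 \dot\Psi=R_1-\frac{2c}{\kappa}\,\frac{\log|y-\tau|}{y-\tau},
\]
with $R_1$ a rational function. In particular, $\dot\Psi$ is smooth on
$J$. Differentiating \eqref{eq:linearized} in $y$ shows that
$(y-\tau)\dot\Psi'$ is rational. However,
\[
 (y-\tau)\dot\Psi'=R_2+\frac{2c}{\kappa}\,\frac{\log|y-\tau|}{y-\tau}
\]
with $R_2$ rational. Since $c\neq0$, this is a contradiction.
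\end{proof}

\section{Contact angle rigidity in higher dimensions}

For $n\geq3$, the system \eqref{eq:exceptional} has an integrability
condition of its own, and no second variation of the hyperplane is
needed.

\begin{proposition}\label{prop:higher}
If $n\geq3$, then alternative \textup{(i)} of
Lemma~\ref{lem:alternative} holds for every good $\pi\in\cO$ and every
$m\in\Sigma_\pi$.
\end{proposition}

\begin{proof}
Suppose that (ii) holds. Rotate the coordinates $y$ so that $a_0$
depends only on $y_1$. Then $\partial_1a_0$ is a nonzero constant. On
a ball in $\inte D$ where $a_0\neq0$, equation \eqref{eq:exceptional}
shows that $\Psi$ is smooth and that the one-form
\[
 \frac{1}{a_0}\sum_{i=1}^{n-1}a_i\,dy_i=d\Psi
\]
is closed. Comparing the two expressions for
$\partial_1\partial_2\Psi$, we find
\[
 (\partial_1a_0)\,a_2=(\partial_1a_2-\partial_2a_1)\,a_0 .
\]
Thus $a_2$ is a constant multiple of $a_0$. This is impossible, since
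$La_2=y_2$ and $La_0=1$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

Assume from now on the hypotheses of Theorem~\ref{thm:main}. We say
that an open set $U\subset\partial K$ is \emph{rotational} if $\fz(E)$
is tangent to $U$ for some subspace $E\subset V$ of dimension $j+1$.
The set $U$ need not be connected.

\subsection{Symmetric bands}

\begin{proposition}\label{prop:band}
Every nonempty open subset of $\cH_K$ contains a point $\pi$ such that
$\partial C_\pi$ has an open neighborhood $B$ in $\partial K$ with one
of the following properties:
\begin{enumerate}
\item[(a)] $B$ lies in the zero set of an irreducible quadratic
polynomial;
\item[(b)] $B$ is rotational.
\end{enumerate}
\end{proposition}

\begin{proof}
The ellipsoidal sections form a closed subset of $\cH_K$. If it
contains the given open set, Lemma~\ref{lem:quadric}(2) gives (a).
Otherwise, choose $\cO,\pi_0,g$ as in Lemma~\ref{lem:selection}, with
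no ellipsoidal section in $\cO$.

The section $C_{\pi_0}$ has type $j$. Hence there is a $j$-dimensional
subspace $E_0\subset\pi_0^\perp$, containing no nonzero constant,
whose unit elements are mirrors of $C_{\pi_0}$. Choose one of them as
$m_0$ in Section~\ref{sub:identity}. The reflections in these mirrors
generate a copy of $O(j)$, which permutes the unit elements of $E_0$
transitively. So all these elements belong to $\Sigma$.

We claim that $\Sigma_\pi$ does not change under parallel displacement
of the hyperplane. Let $\Gamma\subset\Isom(\R^{n+1})$ be the closed
subgroup preserving $\Sigma$. The set $\Sigma_\pi$ depends only on the
coset $g_\pi\Gamma$. For a good $\pi$, consider the Killing field
\[
 \xi=\frac{d}{dt}\Big|_{t=0}g_{\pi+t}\,g_\pi^{-1}.
\]
The constant function $1$ belongs to $W$, and for each
$m\in\Sigma_\pi$ the derivative of $m$ along $\xi$ is $-L1$. By
Propositions~\ref{prop:surface} and~\ref{prop:higher}, for almost
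every $\pi$ this derivative lies in $T_m\Sigma_\pi$ for all
$m\in\Sigma_\pi$. The flow of $\xi$ then preserves $\Sigma_\pi$.
Therefore the Lipschitz map
\[
 \cO\longrightarrow\Isom(\R^{n+1})/\Gamma,\qquad\pi\longmapsto g_\pi\Gamma,
\]
has zero derivative in the direction $1$ almost everywhere. By
Fubini's theorem and continuity, it is constant on every segment
$t\mapsto\pi+t$ in $\cO$. This proves the claim.

It follows that there is $\varepsilon>0$ such that, for all $\pi$
close to $\pi_0$,
\begin{equation}\label{eq:slab}
 r_m\ \text{ preserves }\ \partial K\cap\{|\pi|<2\varepsilon\}
 \quad\text{for every }m\in\Sigma_\pi .
\end{equation}
Put $B=\partial K\cap\{|\pi_0|<\varepsilon\}$. By \eqref{eq:slab}, the
group $O(j)$ above preserves $B$. Hence $Z_{a,m_0}$ is tangent to $B$
for all $a\in E_0$.

One further field comes from tilting. Let
\[
 \pi(s)=\cos s\,\pi_0+\sin s\,m_0,\qquad
 m(s)=m_0\circ g_{\pi(s)}^{-1}.
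\]
The curve $m(s)$ is Lipschitz, so it has a velocity $b$ along some
sequence $s\to0$. From $\langle m(s),\pi(s)\rangle=0$ we obtain
$\langle b,\pi_0\rangle=-1$. In particular, $b\notin E_0$. For
$p\in B$ and small $s$, \eqref{eq:slab} gives
$r_{m_0}r_{m(s)}p\in\partial K$. By \eqref{eq:velocity}, the field
$Z_{b,m_0}$ is tangent to $B$.

Set $E=E_0\oplus\R b$. For $a,a'\in E$ we have
\[
 m_0Z_{a,a'}=a'Z_{a,m_0}-aZ_{a',m_0}.
\]
The hyperplane $\{m_0=0\}$ meets $\inte K$, so $m_0\neq0$ on a dense
open subset of $B$. Thus $\fz(E)$ is tangent to $B$, and (b) holds.
\end{proof}

\subsection{The rotational case}

Suppose that $\partial K$ is rotational, with subspace $E$. By
Lemma~\ref{lem:flow}, the flows of the fields in $\fz(E)$ preserve
$K$. Since $K$ is compact and $Z_{1,a}=\nabla a$, the space $E$
contains no nonzero constant. Its common zero set is therefore an
affine subspace of codimension $j+1$, and $K$ is invariant under the
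group $SO(j+1)$ of rotations about it. This group has the same orbits
as $O(j+1)$. Hence $K$ has type $j+1$.

\subsection{The nonrotational case}

Suppose now that $\partial K$ is not rotational. We show that $K$ is
an ellipsoid.

Call an open set $U\subset\partial K$ \emph{stable} if every Killing
field tangent to some open subset of $U$ is tangent to all of $U$. The
space of tangent Killing fields can only grow when an open set
shrinks, and its dimension is bounded. Hence every open set contains a
stable one. In particular, a Killing field tangent to all stable sets
is tangent to $\partial K$.

\begin{lemma}\label{lem:finite}
There are stable sets $U_0,\ldots,U_n$ whose union is not rotational.
They can all be met by one hyperplane that passes through $\inte K$.
\end{lemma}

\begin{proof}
Start with any stable set $U_0$. Given $U_0,\ldots,U_i$, let $\fh_i$
be the sum of all spaces $\fz(E)$, with $\dim E=j+1$, that are tangent
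to $U_0\cup\cdots\cup U_i$. If $\fh_i=0$, take $U_{i+1}=U_i$.
Otherwise $\fh_i$ is not tangent to $\partial K$, and we choose a
stable set $U_{i+1}$ to which it is not tangent. The subspace
$\fh_{i+1}\subset\fh_i$ is tangent to $U_{i+1}$, so
Lemma~\ref{lem:rank} gives $\rk\fh_{i+1}<\rk\fh_i$. The same lemma
gives $\rk\fh_0\leq n$. Therefore $\fh_n=0$, which is the first
assertion.

Choose regular points $p_i\in U_i$. Some hyperplane contains
$p_0,\ldots,p_n$. If it misses $\inte K$, it is the supporting
hyperplane at each $p_i$. Were this to happen for every choice of the
points, all regular points of $U_0\cup\cdots\cup U_n$ would have the
same normal $\nu$. Any $(j+1)$-dimensional subspace of the
$(n+1)$-dimensional space $\{a\in V:\nabla a\perp\nu\}$ would then
make this union rotational, a contradiction.
\end{proof}

All hyperplanes close to the one in Lemma~\ref{lem:finite} also meet
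every $U_i$. Proposition~\ref{prop:band} therefore gives a band $B$
that meets every $U_i$. This band is not rotational, since otherwise
stability would make $U_0\cup\cdots\cup U_n$ rotational. Thus
$B\subset\{Q=0\}$ for an irreducible quadratic polynomial $Q$.

We need two facts about $Q$. First, $Q$ divides every polynomial that
vanishes on an open subset of $B$. Indeed, the common zero set of two
coprime polynomials has dimension at most $n-1$. Second, $\nabla Q$ is
nonzero and normal to $\partial K$ on a dense open subset of $B$,
because the singular set of the quadric has codimension at least two.

Now let $Z$ be a Killing field tangent to some open subset of $B$.
Then the polynomial $\langle Z,\nabla Q\rangle$ vanishes on that
subset, so it is divisible by $Q$. Hence $Z$ is tangent to all of $B$.
It follows that no open subset of $B$ is rotational.

Let $U\subset\partial K$ be any open set. Since $n\geq2$, some
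hyperplane passes through a point of $B$, a point of $U$ and a point
of $\inte K$. Applying Proposition~\ref{prop:band} to the nearby
hyperplanes, we obtain a band $B'$ that meets both $B$ and $U$. It
cannot be rotational, so it lies in a quadric $\{Q'=0\}$. The
polynomial $Q'$ vanishes on $B\cap B'$ and is therefore a nonzero
constant multiple of $Q$. Thus $Q$ has a zero in $U$.

Since $U$ was arbitrary, $Q$ vanishes on $\partial K$. By
Lemma~\ref{lem:quadric}(1), $K$ is an ellipsoid. The proof of
Theorem~\ref{thm:main} is complete. \qed

\subsection{Sections of lower dimension}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Suppose that all $k$-dimensional sections are mirror symmetric. We
claim that, for $k\leq d\leq n+1$, each $d$-dimensional section is an
ellipsoid or has type $d-k+1$. For $d=k$ this is the hypothesis. The
step from $d$ to $d+1$ is Theorem~\ref{thm:main}, applied to a
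$(d+1)$-dimensional section. The case $d=n+1$ is the desired
conclusion.

Conversely, sections of ellipsoids are mirror symmetric. If $K$ has
type $n+2-k$, the normals of the hyperplanes containing its axis fill
a linear subspace of dimension $n+2-k$. This subspace contains a unit
vector parallel to any given $k$-dimensional affine subspace. The
corresponding reflection preserves $K$ and restricts to a reflection
of the section.
\end{proof}

\begin{remark}
Sections through a single point do not suffice. Let $q$ be a quadratic
form with distinct eigenvalues. For small $\varepsilon>0$, the body
with radial function $1+\varepsilon q$ on the unit sphere is convex.
Each of its central sections is symmetric with respect to the
principal hyperplanes of the restriction of $q$. This body is not an
ellipsoid, and its symmetry group is finite.
\end{remark}

\end{document}
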